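# Murphy's law for finite group schemes in characteristic $p$

Claude

*Autonomous unpublished manuscript*

## Introduction

**(0.1)** Let $\mathfrak G_n$ be the stack over $\mathbb Z$ of finite locally free group schemes of order $n$, not necessarily commutative. It is the quotient by $GL_n$ of the affine scheme of commutative Hopf algebra structures on a free module of rank $n$. By Cartier's theorem its fiber over $\mathbb Q$ is étale, so all its singularities lie over the primes.

The classical results on its local structure are mostly positive. For $n=p$ the only singularity is $ab=p$, by Tate and Oort [TO]. Oort and Mumford [OM] lifted every finite commutative group scheme over a field to characteristic $0$, and observed that the noncommutative group $\alpha_p\rtimes\mu_p$ does not lift. Schoof [Sc] and Torti [To] studied deformations of particular noncommutative group schemes in order to show that they are killed by their order.

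Vakil [Va] asked how bad a deformation space can be, and showed that many moduli spaces satisfy *Murphy's law*: every singularity occurs on them, up to smooth parameters. To our knowledge the question has remained open for finite group schemes. In this paper we answer it for all singularities of characteristic $p$, and in a global form.

**(0.2)** Our main result is the following.

**(0.2.1) Theorem.** *Let $p$ be any prime and $X$ a nonempty quasiprojective scheme over $\mathbb F_p$. There is an integer $e$ such that, for every sufficiently large multiple $n$ of $p^e$, the stack $\mathfrak G_n$ has an open substack $\mathcal U_X$ which is a gerbe over $X$. The morphism $\mathcal U_X\to X$ is smooth. If $n$ is a power of $p$, all the geometric points of $\mathcal U_X$ are infinitesimal group schemes.*

Thus every singularity of finite type over $\mathbb F_p$ is, up to smooth parameters, the deformation space of an infinitesimal group scheme. Moreover, every projective variety over $\mathbb F_p$ classifies the general members of some irreducible component of some $\mathfrak G_n$. Both conclusions hold with the scheme structures; see (4.2).

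The substack $\mathcal U_X$ is open in the stack over $\mathbb Z$. So the theorem accounts for all deformations, including those over rings of mixed characteristic, and the equation $p=0$ is part of its conclusion. We do not determine which singularities with $p\ne0$ occur on $\mathfrak G_n$. Not all of them can, by Cartier's theorem.

**(0.3)** Our group schemes generalize the example of Oort and Mumford. They have the form $U\rtimes\mu_q$, where $U$ has height one and a positively graded Lie algebra, and $q$ is large. The main step is to show that, for suitable degrees, every deformation of such a group scheme comes, after a flat base change, from a deformation of the graded Lie bracket in characteristic $p$. We then choose the degrees so that the brackets describe configurations of linear subspaces.

Several ingredients are borrowed. Gradings were used to control deformations of finite algebras by Jelisiejew [Je]. The encoding of equations by incidences goes back to von Staudt, and underlies the universality theorem of Mnëv [Mn] used in [Va]. The description of a projective scheme by conditions of the form $f(\lambda)\subset\lambda'$ is a variant of a construction of Reineke [Re].

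**(0.4)** The paper is organized as follows. In Section 1 we attach group schemes to graded Lie algebras and find all isomorphisms between them. In Section 2 we determine their deformations and deduce that they form an open substack of $\mathfrak G_n$. In Section 3 we realize any projective scheme as a moduli space of graded Lie algebras of the required kind. Section 4 contains the proof of Theorem 0.2.1 and its consequences.

**(0.5)** "Locally" refers to the fppf topology. A morphism of stacks is a *gerbe* if objects and isomorphisms both lift locally along it. Projective spaces parametrize lines. We will use the following descent property ([EGA], 17.7.7), which extends to algebraic stacks by passing to atlases.

**(0.5.1)** *Let $Y'\to Y\to Z$ be morphisms locally of finite presentation. If $Y'\to Y$ is faithfully flat and $Y'\to Z$ is smooth, then $Y\to Z$ is smooth.*

## 1. Group schemes attached to graded Lie algebras

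**(1.1) The scheme of graded brackets.** We fix a prime $p$.

**(1.1.1) Definition.** *A finite set $\Phi$ of positive integers is sparse if $1\in\Phi$ and none of the integers $pw$ and $pw+w'$, with $w,w'\in\Phi$, belongs to $\Phi$.*

Fix a sparse set $\Phi$ and positive integers $d_w$, $w\in\Phi$. Put
$$\mathfrak g=\bigoplus_{w\in\Phi}\mathfrak g_w,\qquad \mathfrak g_w=\mathbb F_p^{d_w},\qquad e=\sum d_w,\qquad M=(p-1)\sum w\,d_w .$$
Let $L$ be the affine $\mathbb F_p$-scheme of Lie brackets on $\mathfrak g$ such that $[\mathfrak g_w,\mathfrak g_{w'}]\subset\mathfrak g_{w+w'}$, where $\mathfrak g_w=0$ for $w\notin\Phi$. The grading introduces no signs. The group $H=\prod GL(\mathfrak g_w)$ acts on $L$. For an $\mathbb F_p$-algebra $S$ and $x\in L(S)$, we write $\mathfrak g(x)$ for the corresponding Lie algebra over $S$.

**(1.2) The group schemes $U_x$ and $G_x$.** Recall the following fact ([SGA3], Exp. VII$_{\mathrm A}$, 7.2 and 7.4).

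**(1.2.1) Theorem.** *Over an $\mathbb F_p$-algebra $S$, the functor $\operatorname{Lie}$ is an equivalence from finite locally free group schemes killed by the relative Frobenius, with locally free cotangent module at the identity, to restricted Lie algebras which are finite locally free over $S$. The inverse takes a restricted Lie algebra to the spectrum of the dual of its restricted enveloping algebra.*

Let $x\in L(S)$ and let $\eta_1,\dots,\eta_e$ be a homogeneous basis of $\mathfrak g$. Since $pw+w'\notin\Phi$, we have $(\operatorname{ad}\eta_i)^p=0$. So the elements $\eta_i^p$ are central and primitive in the enveloping algebra of $\mathfrak g(x)$. Dividing by them gives a graded Hopf algebra $\mathfrak u(x)$. By the Poincaré–Birkhoff–Witt theorem, it has a basis consisting of the ordered monomials in the $\eta_i$ with exponents less than $p$.

By Jacobson's formula, $\mathfrak g(x)\subset\mathfrak u(x)$ is closed under $p$-th powers. The $p$-th power of an element of degree $w$ has degree $pw\notin\Phi$, so it is zero. Thus $\mathfrak g(x)$ has a unique restricted structure which vanishes on homogeneous elements, and $\mathfrak u(x)$ is its restricted enveloping algebra.

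Let $U_x$ be the corresponding group scheme. Its coordinate algebra is
$$\mathcal O(U_x)=S[\xi_1,\dots,\xi_e]/(\xi_1^p,\dots,\xi_e^p),\qquad \deg\xi_i=\deg\eta_i,$$
with $\xi_i$ dual to $\eta_i$. This Hopf algebra is graded in degrees $0,\dots,M$, and its part of degree $0$ is $S$.

From now on we fix an integer
$$q>2M^2$$
and put $T=\mu_q$ and $n=qp^e$. Note that $w+w'$, $pw$ and $ww'$ are less than $q$ for all $w,w'\in\Phi$. Letting $t\in T$ act on $\mathfrak g_w$ by $t^w$, we define
$$G_x=U_x\rtimes T .$$
This group scheme has order $n$, so $x\mapsto G_x$ is a morphism
$$\gamma:L\longrightarrow\mathfrak G_n .$$

We denote the projection $G_x\to T$ by $\chi$. Conjugation by $T$ grades $\mathcal O(G_x)=\mathcal O(U_x)\otimes\mathcal O(T)$ by $\mathbb Z/q$: a function $f$ has degree $w$ if $f(tgt^{-1})=t^wf(g)$. This is the grading of the first factor. In particular, the part of degree $0$ is $\mathcal O(T)$.

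**(1.3) Isomorphisms.** A graded isomorphism $h:\mathfrak g(x)\to\mathfrak g(y)$ preserves the restricted structures. It therefore induces an isomorphism $h_*:G_x\to G_y$ which is the identity on $T$.

**(1.3.1) Proposition.** *Let $x,y\in L(S)$. Every isomorphism $\varphi:G_x\to G_y$ can be written uniquely as $\operatorname{int}(u)\circ h_*$, where $u\in U_y(S)$ and $h:\mathfrak g(x)\to\mathfrak g(y)$ is a graded isomorphism.*

We first determine the splittings of $\chi$.

**(1.3.2) Lemma.** *Let $\sigma:T\to G_y$ be a homomorphism over $S$ with $\chi\sigma=\operatorname{id}$. There is a unique $u\in U_y(S)$ such that $\sigma(t)=utu^{-1}$.*

*Proof:* Let $T$ act through $\sigma$ on $G_y/T=U_y$. A point $u$ is fixed exactly when $u^{-1}\sigma(t)u\in T$ identically in $t$. Applying $\chi$, we see that this means $\sigma(t)=utu^{-1}$. So it is enough to show that the fixed point scheme is $\operatorname{Spec}S$.

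Put $B=\mathcal O(U_y)$ and $F_w=\bigoplus_{i\le w}B_i$. An element $u't$ of $G_y$ acts on $U_y$ by $u\mapsto u'\cdot tut^{-1}$. The coproduct of $B$ is graded, so this action preserves each $F_w$ and is multiplication by $t^w$ on $F_w/F_{w-1}$.

The action through $\sigma$ is given by a $\mathbb Z/q$-grading $B=\bigoplus B'_w$. By the preceding observation, only $w=0,\dots,M$ occur, and $B'_0=F_0=S$. Since $2M<q$, the sum of the $B'_w$ with $w\ne0$ is an ideal. It is the ideal of the fixed point scheme, and the quotient by it is $S$. $\square$

*Proof of Proposition 1.3.1:* The character $\chi\varphi$ is a conjugation invariant function on $G_x$, so it belongs to $\mathcal O(T)$. Hence $\chi\varphi=\chi^c$ with $c\in\mathbb Z/q$ locally constant on $\operatorname{Spec}S$. We may assume that $c$ is constant. It is invertible because $\chi\varphi$ is faithfully flat, and so $\varphi(U_x)=U_y$.

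Apply the lemma to $\sigma(t)=\varphi(t^{1/c})$. We obtain $u$ such that $\psi=\operatorname{int}(u)^{-1}\varphi$ sends each $t\in T$ to $t^c$. Comparing the weights of $T$ on $\mathfrak g(x)$ and $\mathfrak g(y)$, we find that multiplication by $c$ permutes the image of $\Phi$ in $\mathbb Z/q$.

Since $1\in\Phi$, we can represent $c$ by an element of $\Phi$. The integer $c\cdot\max\Phi$ is then less than $q$, so it belongs to $\Phi$. This forces $c=1$.

Thus $\psi$ is the identity on $T$ and induces a graded isomorphism $h:\mathfrak g(x)\to\mathfrak g(y)$. By Theorem 1.2.1, $\psi=h_*$. The element $u$ is unique by the lemma, and it determines $h$. $\square$

## 2. Deformations

**(2.1) The comparison theorem.** We keep the notation of Section 1. The following is the main result of this section.

**(2.1.1) Theorem.** *Let $k$ be an algebraically closed field of characteristic $p$, and let $x\in L(k)$. Let $R$ be any Artinian local ring with residue field $k$, and $G$ a finite flat group scheme over $R$ with special fiber $G_x$. Then:*

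*(a) We have $p=0$ in $R$.*

*(b) There are a finite flat local $R$-algebra $R'$ and a point $y\in L(R')$ such that $G_{R'}\simeq G_y$.*

A finite flat local extension $R\to R'$ is injective, and $R'$ again has residue field $k$. So we may replace $R$ by such an extension in proving both statements. We write $\mathfrak m$ for the maximal ideal of $R$. The proof occupies (2.2) and (2.3).

**(2.2) Lifting the semidirect product.** Since $G$ is not smooth, the usual lifting theorem for subgroups of multiplicative type does not apply to it. We use a smooth homogeneous space instead.

**(2.2.1) Lemma.** *After a finite flat local extension of $R$, the inclusion $T_k\to G_x$ lifts to a homomorphism $T_R\to G$.*

*Proof:* Embed $G$ in $GL_{n,R}$ by the regular representation. By lifting a basis of weight vectors, we lift $T_k\to G_x\to GL_{n,k}$ to a homomorphism $\iota:T_R\to GL_{n,R}$.

The quotient $Y=GL_{n,R}/G$ is an affine scheme of finite type over $R$, and $GL_{n,R}\to Y$ is a $G$-torsor ([SGA3], Exp. V, 4.1). By (0.5.1), $Y$ is smooth over $R$. The group $T$ acts on $Y$ through $\iota$, and $T_k$ fixes the image $z_0\in Y(k)$ of the identity.

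The ideal of $z_0$ is therefore graded. Choose homogeneous elements of this ideal which give a basis of the cotangent space of $Y_k$ at $z_0$. They define an equivariant morphism from $Y$ to a linear representation of $T$, which is étale at $z_0$. The connected component through $z_0$ of the preimage of the zero section is $T$-stable and isomorphic to $\operatorname{Spec}R$. So it is a fixed point $z\in Y(R)$.

The fiber of $GL_{n,R}\to Y$ over $z$ is finite and flat over $R$. Let $R'$ be its local ring at the identity of $GL_n(k)$, and let $g\in GL_n(R')$ be the tautological point. As $z$ is fixed, the homomorphism $t\mapsto g^{-1}\iota(t)g$ takes values in $G_{R'}$. It lifts the given inclusion, because $g$ reduces to the identity. $\square$

We replace $R$ by $R'$ and fix such a lift.

**(2.2.2) Lemma.** *We have $G=U\rtimes T$, where $B=\mathcal O(U)$ is a Hopf algebra free over $R$, graded by the integers $0,\dots,M$, with $B_0=R$ and $B\otimes k=\mathcal O(U_x)$. The grading describes the action of $T$.*

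*Proof:* Conjugation by $T$ grades the Hopf algebra $A=\mathcal O(G)$ by $\mathbb Z/q$. Each $A_w$ is free over $R$. By looking at the special fiber, we see that only $w=0,\dots,M$ occur. Since $2M<q$, the product and coproduct preserve these degrees as integers. In particular, $A_0$ is a Hopf subalgebra.

The restriction map $A_0\to\mathcal O(T)$ is a map of finite free modules which is bijective modulo $\mathfrak m$. So it is bijective, and its inverse defines a homomorphism $G\to T$ which is the identity on $T$. Let $U$ be its kernel. Then $G=U\rtimes T$ and $A\simeq B\otimes\mathcal O(T)$, which gives the remaining assertions. $\square$

**(2.3) The equations $\xi_i^p=0$ and $p=0$.** Lift the generators of $\mathcal O(U_x)$ to homogeneous elements of $B$, again denoted $\xi_i$. Their monomials with exponents less than $p$ form a basis of $B$. We use the reduced coproduct
$$\overline\Delta(b)=\Delta(b)-b\otimes1-1\otimes b .$$

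**(2.3.1) Lemma.** *We have $\xi_i^p\in pB$ for all $i$.*

*Proof:* We work over $R/pR$, that is, we assume that $p=0$.

The primitive elements of $\mathcal O(U_x)$ are the linear forms on $\mathfrak u(x)$ which vanish on $1$ and on the square of the augmentation ideal. Since $\mathfrak u(x)$ is generated by $\mathfrak g(x)$, they occur only in degrees belonging to $\Phi$. For $w\in\Phi$ we have $pw\notin\Phi$, so
$$\overline\Delta:B_{pw}\longrightarrow(B\otimes B)_{pw}$$
is injective modulo $\mathfrak m$. As a map of finite free modules over a local ring, it is therefore injective.

We now argue by induction on $w=\deg\xi_i$. Write $\overline\Delta(\xi_i)=\sum b'\otimes b''$, where $b'$ and $b''$ have degrees strictly between $0$ and $w$. They are polynomials without constant term in generators of smaller degree, so their $p$-th powers vanish by induction. It follows that $\overline\Delta(\xi_i^p)=0$, and hence $\xi_i^p=0$. $\square$

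**(2.3.2) Lemma.** *We have $p=0$ in $R$.*

*Proof:* Since $1\in\Phi$, we may assume that $\xi=\xi_1$ has degree $1$. It is then primitive. By the previous lemma, $\xi^p=pb$ for some $b\in B_p$. Put
$$C=\sum_{j=1}^{p-1}\frac1p\binom pj\,\xi^j\otimes\xi^{p-j};$$
the coefficients are integers. Applying $\overline\Delta$ to $\xi^p=pb$ gives
$$p\,\bigl(C-\overline\Delta(b)\bigr)=0 .$$

Suppose that $p\ne0$ in $R$. The annihilator of $p$ is then contained in $\mathfrak m$. As $B\otimes B$ is free, we obtain $C=\overline\Delta(b)$ in $\mathcal O(U_x)\otimes\mathcal O(U_x)$.

Restrict this identity to the subgroup $\alpha_p\subset U_x$ with Lie algebra $k\eta_1$. Its coordinate algebra is the graded quotient $k[\xi]/(\xi^p)$. This is zero in degree $p$, so $b$ restricts to $0$. But $C$ does not restrict to $0$, since the coefficient of $\xi\otimes\xi^{p-1}$ is $1$. This is a contradiction. $\square$

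This proves part (a) of Theorem 2.1.1. It also shows that
$$B=R[\xi_1,\dots,\xi_e]/(\xi_1^p,\dots,\xi_e^p),$$
so Theorem 1.2.1 applies to $U$. The action of $T$ decomposes $\operatorname{Lie}U$ into free modules of rank $d_w$ and weight $w\in\Phi$. The bracket adds weights and the $p$-operation multiplies them by $p$. By the choice of $q$, these statements hold for the weights as integers.

Thus, after a choice of homogeneous basis, $\operatorname{Lie}U=\mathfrak g(y)$ for some $y\in L(R)$, and the $p$-operation vanishes on homogeneous elements. We conclude that $U\simeq U_y$ compatibly with $T$, and so $G\simeq G_y$. This proves part (b). $\square$

**(2.4) An open substack of $\mathfrak G_n$.** We now pass from Artinian rings to the whole stack.

**(2.4.1) Theorem.** *(a) The morphism $\gamma:L\to\mathfrak G_n$ is flat. Its image is an open substack $\mathcal U\subset\mathfrak G_n$, on which $p=0$.*

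*(b) There is a gerbe $\rho:\mathcal U\to[L/H]$ whose composition with $\gamma$ is the quotient morphism.*

*Proof:* (a) Choose a smooth atlas $Z\to\mathfrak G_n$ of finite type over $\mathbb Z$, and put $W=L\times_{\mathfrak G_n}Z$. This is a scheme of finite type over $\mathbb F_p$. We must show that $W\to Z$ is flat at each closed point of $W$.

Let $z\in Z$ be the image of such a point. By faithful flatness of strict henselization and the local criterion of flatness, it suffices to show that $W\times_Z\operatorname{Spec}R$ is flat over $R$ for every Artinian local quotient $R$ of $\mathcal O_{Z,z}^{\rm sh}$.

The group scheme over $R$ given by $\operatorname{Spec}R\to\mathfrak G_n$ has special fiber $G_x$ for some $x\in L(\overline{\mathbb F}_p)$. Take $R'$ and $y$ as in Theorem 2.1.1. The scheme $W\times_Z\operatorname{Spec}R'$ parametrizes pairs $(x',\varphi)$, where $x'$ is a point of $L$ and $\varphi:G_{x'}\to G_y$ is an isomorphism. By Proposition 1.3.1, these correspond to pairs $(u,h)$ in $U_y\times H$, with $x'=h^{-1}y$. Hence
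$$W\times_Z\operatorname{Spec}R'\simeq U_y\times_{R'}H_{R'},$$
which is flat over $R'$. Flatness descends to $R$.

Being flat and of finite presentation, $\gamma$ has open image $\mathcal U$. Since $L\to\mathcal U$ is faithfully flat, $p=0$ on $\mathcal U$.

(b) By (a), the objects of $\mathcal U$ are exactly the group schemes which are locally of the form $G_x$. Send $G_x$ to $x$, and $\operatorname{int}(u)\circ h_*$ to $h$. This is well defined by Proposition 1.3.1. It respects base change, and it respects composition because
$$\operatorname{int}(u)\,h_*\operatorname{int}(u')\,h'_*=\operatorname{int}\bigl(u\,h_*(u')\bigr)\,(hh')_* .$$
So it extends to a morphism of stacks $\rho$. Objects and isomorphisms lift locally along $\rho$ by construction. $\square$

## 3. Projective schemes as moduli of graded Lie algebras

Our goal in this section is the following statement.

**(3.0.1) Theorem.** *Let $X$ be a nonempty projective scheme over $\mathbb F_p$. There are a sparse set $\Phi$, integers $d_w$, an $H$-invariant open subscheme $L_X\subset L$, and a smooth surjective $H$-invariant morphism $L_X\to X$ such that any two $S$-points of $L_X$ with the same image in $X$ are locally conjugate under $H$.*

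**(3.1) Incidence Lie algebras.** An *incidence datum* consists of two disjoint finite sets $\mathcal A$ and $\mathcal B$, a relation $a<b$ between some of their elements, a nonzero finite-dimensional $\mathbb F_p$-vector space $V$, and positive integers $r_b\le\dim V$ for $b\in\mathcal B$. We put $r_a=1$ for $a\in\mathcal A$. Let
$$\operatorname{Conf}\subset\prod_{v\in\mathcal A\sqcup\mathcal B}\operatorname{Gr}(r_v,V)$$
be the closed subscheme of families of subbundles $(V_v)$ such that $V_a\subset V_b$ whenever $a<b$.

Adjoin a least element $0$ and a greatest element $\infty$ to $\mathcal A\sqcup\mathcal B$. This gives a partially ordered set $P$. List its elements as $0=v_0,v_1,\dots,v_m=\infty$, compatibly with the order, and put
$$\omega(v_0)=0,\qquad \omega(v_i)=(p+3)^{i-1}\quad(i\ge1).$$
For $v<v'$ put $w(v,v')=\omega(v')-\omega(v)$. Let $\Phi$ be the set of these positive integers.

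**(3.1.1) Lemma.** *The integers $w(v,v')$ are distinct. A sum of two of them belongs to $\Phi$ if and only if it has the form $w(v,v')+w(v',v'')$. The set $\Phi$ is sparse.*

*Proof:* Suppose that $\sum c_v\omega(v)=0$, where the $c_v$ are integers with $\sum c_v=0$ and $|c_v|\le p+2$. Considering the largest power of $p+3$ which occurs, we see that $c_v=0$ for $v\ne0$, and then $c_0=0$ as well.

All the relations in question have this form. We may therefore replace $w(v,v')$ by the vector $\varepsilon_{v'}-\varepsilon_v\in\mathbb Z^P$. The first two assertions are then clear.

For the third, note that $w(0,v_1)=1$, and that no such vector is $p$ times another. Suppose that $p\alpha+\alpha'=\alpha''$ for three such vectors. The coordinates of $\alpha''$ have absolute value at most $1$, which forces $p=2$ and $\alpha'=-\alpha$. This is impossible, since both $\alpha$ and $\alpha'$ correspond to positive integers. $\square$

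We define $\mathfrak g$ as follows. In degree $w(0,v)$ we put a space $M_v$ of dimension $r_v$, with $M_\infty=V$. In degree $w(v,v')$, for $0<v<v'$, we put a line with generator $\eta_{vv'}$.

By the lemma, a graded alternating bracket on $\mathfrak g$ is given by linear maps and scalars
$$m_{v'v}=[\eta_{vv'},-]:M_v\to M_{v'},\qquad [\eta_{b\infty},\eta_{ab}]=c_{ab}\,\eta_{a\infty}.$$
A nonzero double bracket requires a chain of four elements of $P$. The only such chains are $0<a<b<\infty$. So the Jacobi identity amounts to
$$m_{\infty b}\,m_{ba}=c_{ab}\,m_{\infty a}\qquad(a<b).\tag{3.1.2}$$
These are the equations of $L$.

Let $L^\circ\subset L$ be the $H$-invariant open subscheme on which all the $c_{ab}$ are invertible and all the $m_{\infty v}$ are injective on fibers. Taking the images of the $m_{\infty v}$ defines a morphism
$$\pi:L^\circ\to\operatorname{Conf}.$$
It is $H$-equivariant, where $H$ acts on $\operatorname{Conf}$ through its factor $GL(V)$.

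**(3.1.3) Lemma.** *The morphism $\pi$ is a torsor under the subgroup*
$$H_1=\prod_{v\in\mathcal A\sqcup\mathcal B}GL(M_v)\times\prod_{a<b}\mathbb G_m\ \subset H,$$
*where the second product rescales the $\eta_{ab}$.*

*Proof:* To lift a configuration $(V_v)$, one chooses isomorphisms $m_{\infty v}:M_v\to V_v$ and units $c_{ab}$. Equation (3.1.2) then has a unique solution $m_{ba}$. The group $H_1$ acts simply transitively on these choices. $\square$

**(3.2) The incidence datum of $X$.** Embed $X$ in a projective space $\mathbb P(E')$, with $r=\dim E'\ge3$, as a scheme-theoretic intersection of quadrics. This is possible because a high Veronese embedding presents $X$ as a linear section of a Veronese variety, and a linear equation $\ell=0$ can be replaced by the equations $x_i\ell=0$.

Fix coordinates $x_1,\dots,x_r$ on $E'$. Let $E\subset E'\otimes E'$ be the space of symmetric matrices $(z_{ij})$ which satisfy $\sum_{i\le j}a_{ij}z_{ij}=0$ for each of the defining quadrics $\sum_{i\le j}a_{ij}x_ix_j$. It is nonzero because $X$ is nonempty. Let $f_i:E\to E'$ take a matrix to its $i$-th column. Put $V=E\oplus E'$, and let $\Gamma_i\subset V$ be the graph of $f_i$.

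We take the following incidence datum.

- The set $\mathcal A$ consists of all $\mathbb F_p$-rational lines in $V$, and additional elements $\lambda,\lambda',\lambda_1,\dots,\lambda_r$.
- The set $\mathcal B$ consists of a separate copy of each nonzero $\mathbb F_p$-rational subspace $b\subset V$, with $r_b=\dim b$, and one additional element $\Pi$, with $r_\Pi=2$.
- A rational line is less than each rational subspace containing it. Further, $\lambda<E$, $\lambda'<E'$ and $\lambda_i<\Gamma_i$. Finally, $\lambda$, $\lambda'$ and all the $\lambda_i$ are less than $\Pi$.

Choose a basis $e_1,\dots,e_N$ of $V$ and put $e_0=e_1+\dots+e_N$. Let $\operatorname{Conf}^\circ$ be the open subscheme on which the lines $V_{\langle e_0\rangle},\dots,V_{\langle e_N\rangle}$ form a projective frame, that is, any $N$ of them span $V$. The group $PGL(V)$ acts simply transitively on frames. Hence
$$\operatorname{Conf}^\circ\simeq PGL(V)\times C,\tag{3.2.1}$$
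where $C$ is the closed subscheme on which $V_{\langle e_i\rangle}=\langle e_i\rangle$ for $i=0,\dots,N$.

**(3.2.2) Proposition.** *The scheme $C$ is isomorphic to $X$.*

*Proof:* Consider a point of $C$ with values in an arbitrary $\mathbb F_p$-algebra $S$. Call a rational line or subspace $v$ *fixed* if $V_v=v\otimes S$. We first show that all of them are fixed.

An inclusion of subbundles of equal rank is an equality. Therefore a rational subspace spanned by fixed lines is fixed, and a rational line which is an intersection of fixed subspaces is fixed. For distinct $i,j\ge1$, the line
$$\langle e_i+e_j\rangle=\langle e_i,e_j\rangle\cap\langle e_l:\ 0\le l\le N,\ l\ne i,j\rangle$$
is thus fixed. Choose a third index $l\ge1$. For $a\in\mathbb F_p$ we have
$$\langle e_i+ae_j+e_l\rangle=\langle e_i+ae_j,\ e_l\rangle\cap\langle e_i+e_l,\ e_j\rangle,$$
$$\langle e_i+(a-1)e_j\rangle=\langle e_i+ae_j+e_l,\ e_j+e_l\rangle\cap\langle e_i,e_j\rangle .$$
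Starting from $a=1$, we see that all the lines $\langle e_i+ae_j\rangle$ are fixed.

Any rational line has the form $\langle e_i+\sum_{j\ne i}a_je_j\rangle$. It is the intersection, over $j\ne i$, of the hyperplanes spanned by $e_i+a_je_j$ and the $e_l$ with $l\ge1$, $l\ne i,j$. So all rational lines, and hence all rational subspaces, are fixed.

It remains to describe the additional elements. We denote their subbundles by the same letters. Since $\lambda\subset E\otimes S$ and $\lambda'\subset E'\otimes S$, we must have $\Pi=\lambda\oplus\lambda'$. The projection $\Gamma_i\to E$ is an isomorphism, and takes $\lambda_i$ to a line subbundle contained in $\lambda$. So $\lambda_i$ is the graph of $f_i|_\lambda$. It follows that $C(S)$ is the set of pairs $(\lambda,\lambda')$ such that
$$f_i(\lambda)\subset\lambda'\qquad(i=1,\dots,r).$$

Locally, choose generators $z$ of $\lambda$ and $v$ of $\lambda'$. The conditions say that $z=v\otimes v'$ for some vector $v'$. After further localization some coordinate of $v$ is invertible, and the symmetry of $z$ gives $v'=cv$. The scalar $c$ is a unit because $z$ generates a subbundle. Thus $\lambda=\lambda'\otimes\lambda'$.

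By the definition of $E$, this line lies in $E\otimes S$ exactly when $\lambda'\in X(S)$. Conversely, each $\lambda'\in X(S)$ gives a point of $C(S)$ in this way. Hence $C(S)=X(S)$, naturally in $S$. $\square$

**(3.3) Proof of Theorem 3.0.1.** Put $L_X=\pi^{-1}(\operatorname{Conf}^\circ)$. The composition
$$L_X\longrightarrow\operatorname{Conf}^\circ\simeq PGL(V)\times X\longrightarrow X$$
is smooth, surjective and $H$-invariant, by (3.1.3), (3.2.1) and (3.2.2).

If two points of $L_X(S)$ have the same image in $X$, their configurations differ by an element of $PGL(V)(S)$. This element lifts locally to $GL(V)\subset H$. After applying the lift, the two points have the same configuration, and so they differ by an element of $H_1$. $\square$

## 4. Universality of the stack of finite group schemes

**(4.1) Proof of Theorem 0.2.1.** The assertion passes to open subschemes of $X$, so we may assume that $X$ is projective. Take $\Phi$, $d_w$ and $L_X$ as in Theorem 3.0.1, and define $e$ and $M$ as in (1.1). Every multiple $n$ of $p^e$ with $n>2M^2p^e$ can be written as $qp^e$ with $q>2M^2$. So Sections 1 and 2 apply to it.

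With $\rho$ as in Theorem 2.4.1, put
$$\mathcal U_X=\rho^{-1}\bigl([L_X/H]\bigr).$$
This is an open substack of $\mathfrak G_n$. Both arrows in
$$\mathcal U_X\longrightarrow[L_X/H]\longrightarrow X$$
are gerbes, by Theorems 2.4.1 and 3.0.1. Hence their composition is a gerbe.

The morphism $L_X\to\mathcal U_X$ is faithfully flat of finite presentation, and $L_X\to X$ is smooth. By (0.5.1), $\mathcal U_X\to X$ is smooth. Finally, if $n$ is a power of $p$, then so is $q$, and the groups $U_x\rtimes\mu_q$ are infinitesimal. $\square$

**(4.2) Consequences.** Let $k$ be an algebraically closed field of characteristic $p$. By the *deformation ring* of a finite group scheme over $k$ we mean a hull of its deformation functor on Artinian local $W(k)$-algebras with residue field $k$.

**(4.2.1) Corollary.** *Let $X$ be a scheme of finite type over $\mathbb F_p$, and let $x\in X(k)$. There is an infinitesimal group scheme over $k$ whose deformation ring is*
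$$\widehat{\mathcal O}_{X_k,x}[[t_1,\dots,t_j]]$$
*for some $j\ge0$.*

*Proof:* Replace $X$ by an affine neighborhood of $x$, and apply Theorem 0.2.1 with $n$ a power of $p$. Choose $G\in\mathcal U_X(k)$ over $x$. Since $\mathcal U_X$ is open in $\mathfrak G_n$, it contains every deformation of $G$. Since it is smooth over $X$, the deformation ring of $G$ is formally smooth over $\widehat{\mathcal O}_{X_k,x}$. $\square$

**(4.2.2) Corollary.** *Let $X$ be an irreducible projective scheme over $\mathbb F_p$. For every sufficiently large power $n$ of $p$, the stack $\mathfrak G_n$ has an irreducible component, supported in characteristic $p$, with a dense open subset whose isomorphism classes over $k$ are in bijection with $X(k)$. The stack is generically reduced along this component if and only if $X$ is generically reduced.*

*Proof:* The smooth gerbe $\mathcal U_X\to X$ is a homeomorphism and is bijective on isomorphism classes of $k$-points. So $\mathcal U_X$ is an irreducible open substack, and its closure is a component. The last assertion follows from smoothness. $\square$

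**(4.2.3) Examples.** (a) Let $X=\operatorname{Spec}\mathbb F_p[t]/(t^m)$ with $m\ge2$. We obtain an infinitesimal group scheme over $k$ which is an open point of $\mathfrak G_n$. By smoothness, the natural morphism $\operatorname{Spec}k[t]/(t^m)\to X$ lifts to a deformation of it. This deformation does not extend to $k[t]/(t^{m+1})$, because the morphism to $X$ does not.

(b) Let $X$ be integral with function field $K$, and let $G$ be the group scheme at a geometric generic point of $\mathcal U_X$. A model of $G$ over a field $F$ defines a morphism $\operatorname{Spec}F\to X$ with image the generic point. So every field of definition of $G$ contains $K$. Here $K$ can be any finitely generated field of characteristic $p$.
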